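# Growth of groups and the $\ell^p$-spectra of random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $p\in[1,\infty]$, $p\ne2$. We prove that a finitely generated group has subexponential growth if and only if every finitely supported symmetric random walk on it has real $\ell^p$-spectrum. This is a converse to Hulanicki's theorem of 1966. It classifies the quasi-Hermitian discrete groups and answers, for all discrete groups, a question of Samei and Wiersma on $p$-pseudofunctions. If infinite support is allowed, the same condition characterizes the virtually nilpotent groups. We also recover the exponential growth rate exactly from $\ell^p$-spectral radii.

## 1. Introduction

Let $G$ be a discrete group. Each $f\in\ell^1(G)$ acts on $\ell^p(G)$ by left convolution. Write $\|f\|_{p\to p}$, $\sigma_p(f)$ and $r_p(f)$ for the norm, spectrum and spectral radius of this operator. The group is *Hermitian* if $\sigma_1(f)\subset\mathbb R$ for all $f=f^*\in\ell^1(G)$. It is *quasi-Hermitian* if this holds for all finitely supported $f=f^*$. We determine for which groups the $\ell^p$- and $\ell^2$-spectra agree.

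### Previous results

By work of Hulanicki [Hu] and Barnes [Ba], subexponential growth makes $\sigma_p(f)$ independent of $p$ for finitely supported $f$. Sturm [St] and Bauer–Hua–Keller [BHK] proved analogues for manifolds and graphs. In the converse direction, the following was known.

* Jenkins [Je] showed that a group containing a free subsemigroup of rank two is not Hermitian, and in fact not quasi-Hermitian. Palma [Pa] showed that a group is not Hermitian if it contains a set whose growth rate exceeds an explicit threshold.
* Samei and Wiersma [SW] proved that quasi-Hermitian groups are amenable. They obtained the equivalence with subexponential growth for *elementary amenable* groups.
* They asked whether their amenability theorem extends to $\mathrm{PF}_p^*(G)$ for $p\ne1,2,\infty$. This algebra is the completion of $\ell^1(G)$ in the norm $\max(\|f\|_{p\to p},\|f\|_{p'\to p'})$. They settled the cases of rapid decay groups and Kunze–Stein groups.
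* Omland [Om] recently proved that a discrete group is Hermitian exactly when it has no ICC quotient. An *ICC group* is a nontrivial group whose nontrivial conjugacy classes are all infinite.

Omland's theorem concerns $p=1$, and his construction uses complex coefficients and infinite support. It cannot give finite support in general, because it also applies to groups of intermediate growth, which are quasi-Hermitian.

### New results

**Theorem A.** *Let $G$ be a discrete group and $p\in[1,\infty]\setminus\{2\}$. The following are equivalent.*

(a) *Every finitely generated subgroup of $G$ has subexponential growth.*

(b) *$\sigma_p(f)=\sigma_2(f)$ for every $f\in\mathbb CG$.*

(c) *$\sigma_p(\mu)\subset\mathbb R$ for every finitely supported symmetric probability measure $\mu$ on $G$.*

*If (a) fails, then for each $\varepsilon>0$ there is one such $\mu$ with $\sigma_p(\mu)\not\subset\mathbb R$ for all $p$ satisfying $|1/p-1/2|\ge\varepsilon$. Its support can be required to contain any given finite set.*

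Since $\sigma_p(f)\subset\operatorname{Sp}_{\mathrm{PF}_p^*(G)}(f)\subset\sigma_1(f)$, we obtain the following.

**Corollary.** *A discrete group is quasi-Hermitian if and only if it satisfies (a). For each $p\ne2$, condition (a) is also equivalent to every self-adjoint element of $\mathbb CG$ having real spectrum in $\mathrm{PF}_p^*(G)$. In particular, the latter condition implies amenability.*

**Theorem B.** *Let $G$ be a discrete group and $p\in[1,\infty]\setminus\{2\}$. The following are equivalent.*

(a) *$G$ has no ICC quotient.*

(b) *$\sigma_p(f)=\sigma_2(f)$ for every $f\in\ell^1(G)$.*

(c) *$\sigma_p(\mu)\subset\mathbb R$ for every symmetric probability measure $\mu$ on $G$.*

Groups with no ICC quotient are amenable, and the finitely generated ones are exactly the virtually nilpotent groups (see [FHTV]). In both theorems, the new implication is (c)⇒(a).

**Theorem C.** *Let $G$ be finitely generated, with word balls $B_R$ and growth rate $v=\lim R^{-1}\log|B_R|$. Put*
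$$\Lambda_p(R)=\sup\{r_p(f):\operatorname{supp}f\subset B_R,\ \|f\|_{2\to2}\le1\}.$$
*Then for every $p\in[1,\infty]$,*
$$\lim_{R\to\infty}\frac{\log\Lambda_p(R)}R=\Big|\frac1p-\frac12\Big|\,v.$$

The measures we construct have non-uniform weights, and we make no claim about a prescribed simple random walk. Discreteness is essential in Theorem A: the real $ax+b$ group is Hermitian and has exponential growth.

### Method

Our method resembles an idea of Hebisch, Ludwig and Müller [HLM] for solvable Lie groups. They twist a heat kernel by a holomorphic family of characters. They then use the holomorphic dependence of an eigenvalue on the twist, together with transference, to force the $L^p$-spectrum off the real line.

A discrete group need not have nontrivial characters, and their compactness argument is unavailable. We twist *words* instead of group elements, and we work with the subharmonic function $\log r_p$. This gives elements whose $\ell^p$-spectral radius is far larger than their $\ell^2$-operator norm (Section 3). Further holomorphic deformations turn such elements into symmetric probability measures (Section 4).

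## 2. Conventions and standard facts

We write $f=\sum f(g)g$ and $f^*(g)=\overline{f(g^{-1})}$. Products are convolutions. The expressions $\bar f$, $\operatorname{Re}f$, $|f|$ and $f\ge h$ are understood coefficientwise. We have
$$\|f\|_p\le\|f\|_{p\to p}\le\|f\|_1.$$
By duality, $\sigma_{p'}(f^*)$ is the complex conjugate of $\sigma_p(f)$. The symbol $\mathbb E$ denotes integration over a torus against Haar probability measure.

**(F1) Riesz–Thorin.** Let $1\le p<s<2$ and $1/s=(1-\theta)/p+\theta/2$. If an operator $X$ is bounded on $\ell^p$ and $\ell^2$, then it is bounded on $\ell^s$, and $r_s(X)\le r_p(X)^{1-\theta}r_2(X)^\theta$.

**(F2) Vesentini [Ve].** If $a(\zeta)$ is holomorphic with values in a Banach algebra, then $\log r(a(\zeta))$ is subharmonic. In particular, for a polynomial $a$ we have $r(a(0))\le\sup_{|\zeta|=1}r(a(\zeta))$.

**(F3) Jensen.** Let $Q$ be a nonzero polynomial in an ordered list of variables. If $c$ is the coefficient of its lexicographically smallest monomial, then $\mathbb E\log|Q|\ge\log|c|$. This follows by applying Jensen's formula to one variable at a time.

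**(F4) Random matrices.** If $Z$ is an $N\times N$ matrix with independent entries uniform on the unit circle $\mathbb T$, then $\mathbb E\|Z\|\le C_0\sqrt N$ for an absolute constant $C_0$. This follows from [V, Theorem 4.4.5], applied to the real and imaginary parts.

**(F5) Amenability.** Suppose $G$ is amenable and $1\le p<\infty$.

* Every unitary representation $\rho$ satisfies $\|\rho(f)\|\le\|f\|_{2\to2}$.
* A bounded operator on $\ell^p(G)$ commuting with right translations is bounded on $\ell^2(G)$ (Herz [Hz]).
* For a quotient map $\pi:G\to\Gamma$, the norm of the pushforward $\pi f$ acting on $\ell^p(\Gamma)$ is at most $\|f\|_{p\to p}$ (transference [CW, Theorem 2.4]). Hence $r_p(\pi f)\le r_p(f)$.

## 3. Holomorphic twists of words

Let $S\subset G$ be finite and symmetric. Let $W$ be a set of $N$ words over $S$, and let $k\ge1$. A word $u$ has length $|u|$ and, inside $\mathbb CG$, stands for the group element it represents. For $y\in\mathbb T$ and $Z\in\mathbb T^{W\times W}$, define
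$$F=\sum_{u_0,\dots,u_k\in W}y^{|u_0|+\dots+|u_k|}\,Z(u_0,u_1)\cdots Z(u_{k-1},u_k)\;u_0u_1\cdots u_k.\tag{3.1}$$
Like a Rudin–Shapiro polynomial, $F$ has nearly square-root cancellation on $\ell^2$.

**Lemma 3.1.** *We have $\|F\|_1\le N^{k+1}$ and $\|F\|_{2\to2}\le N\|Z\|^k$. Moreover,*
$$\mathbb E\log(N\|Z\|^k)\le(1+k/2)\log N+k\log C_0.\tag{3.2}$$

*Proof.* The first bound counts the terms. On $\mathbb C^W\otimes\ell^2(G)$, let $U$ be the block diagonal unitary whose $u$-th block is convolution by $y^{|u|}u$. Let $J\xi=(\xi,\dots,\xi)$, so that $\|J\|^2=N$. Convolution by $F$ equals
$$J^*U\big((Z\otimes1)U\big)^kJ,$$
which gives the second bound. Finally, (3.2) follows from (F4) and concavity of the logarithm. ∎

The next lower bound is in the spirit of Herman's subharmonicity method for Lyapunov exponents [He].

**Lemma 3.2.** *Let $f\in\mathbb CG$ depend polynomially on finitely many variables in $\mathbb T$, and let $1\le q<\infty$. Suppose there are finite sets $E_n\subset G$ and constants $a,b,c$ such that, for all $n\ge1$,*
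$$\log|E_n|\ge an-c,\qquad \mathbb E\log|f^n(g)|\ge-bn-c\quad(g\in E_n).$$
*Then $\mathbb E\log r_q(f)\ge a/q-b$.*

*Proof.* By the arithmetic–geometric mean inequality,
$$\log\|f^n\|_{q\to q}\ge\log\|f^n\|_q\ge\frac1q\log|E_n|+\frac1{|E_n|}\sum_{g\in E_n}\log|f^n(g)|.$$
Integrate and divide by $n$. The functions $n^{-1}\log\|f^n\|_{q\to q}$ are uniformly bounded above and converge pointwise to $\log r_q(f)$. The reverse Fatou lemma finishes the proof. ∎

**Proof of Theorem C.** By duality, assume $p\le2$. If $\operatorname{supp}f\subset B_R$, then $\|f^n\|_1\le|B_{nR}|^{1/2}\|f^n\|_2$. Therefore
$$r_1(f)\le e^{vR/2}\|f\|_{2\to2}.\tag{3.3}$$
Together with (F1), this gives $\Lambda_p(R)\le e^{(1/p-1/2)vR}$.

For the lower bound, let $W$ contain one word for each element of $B_L$. Then $\log N=vL+o(L)$, and $F$ is supported in $B_{(k+1)L}$.

For each $g\in E_n:=B_{n(k+1)L}$, the coefficient $F^n(g)$ is a nonzero polynomial in $y,Z$ with nonnegative integer coefficients. Thus $\mathbb E\log|F^n(g)|\ge0$ by (F3). Submultiplicativity gives $|E_n|\ge e^{vn(k+1)L}$. Lemmas 3.1 and 3.2 now yield
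$$\log\Lambda_p((k+1)L)\ge\mathbb E\log\frac{r_p(F)}{N\|Z\|^k}\ge\Big(\frac{k+1}p-1-\frac k2\Big)vL-o(L).$$
Divide by $(k+1)L$, and let first $L$ and then $k$ tend to infinity. Since $\Lambda_p$ is nondecreasing, the result follows. ∎

## 4. From a large spectral radius to a random walk

**Lemma 4.1.** *For elements $a,b$ of a Banach algebra,*
$$\text{(i)}\ \ r(a)\le\sup_{|\zeta|=1}r(\bar\zeta a+\zeta b),\qquad\text{(ii)}\ \ r(a)\le4\sup_{0\le t\le1}r(ta-b).$$

*Proof.* For (i), apply (F2) to $a+\zeta^2b$. For (ii), apply it to $(1-\zeta)^2a+4\zeta b$. On the unit circle this polynomial equals $-4\zeta(ta-b)$, where $t=|1-\zeta|^2/4$. ∎

**Lemma 4.2.** *For $1<s<q<2$ there is a constant $C_1=C_1(s,q)$ with the following property. If $b\in\ell^1(G)$ satisfies $\|b\|_{2\to2}\le2$ and $r_q(b)>C_1$, then $\sigma_s(b)$ meets $[4,\infty)$.*

*Proof.* The function $\Psi(w)=16w/(1+w)^2$ maps the unit disc conformally onto $\Omega=\mathbb C\setminus[4,\infty)$. Let $\Phi=\Psi^{-1}$ and $\kappa=\max_{|z|\le2}|\Phi(z)|<1$.

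Suppose $\sigma_s(b)\subset\Omega$. Define $X=\Phi(b)$ on $\ell^s$ and on $\ell^2$ using one contour in $\Omega$ that surrounds both spectra. Since $\ell^s\subset\ell^2$, the two resolvents agree on $\ell^s$, and hence so do the two definitions of $X$.

We have $r_s(X)<1$ and $r_2(X)\le\kappa$. By (F1), $r_q(X)\le\kappa^\theta$ for some $\theta=\theta(s,q)>0$. The identity $b=\Psi(X)$ holds on $\ell^2$. The power series for $\Psi(X)$ also converges in operator norm on $\ell^q\subset\ell^2$, so the identity holds there too. Thus
$$r_q(b)\le16\kappa^\theta/(1-\kappa^\theta)^2=:C_1.\qquad∎$$

The next lemma is a form of the spectral interpolation argument of [SW].

**Lemma 4.3.** *Let $h=h^*\in\ell^1(G)$ and $1\le p<s<2$. If $0\in\sigma_s(h)\setminus\sigma_2(h)$, then $\sigma_p(h)\not\subset\mathbb R$.*

*Proof.* Otherwise $\sigma_p(h)\subset I=[-\|h\|_1,\|h\|_1]$. Choose a continuous $\varphi:I\to[0,1]$ with $\varphi(0)=1$ and $\varphi=0$ on $\sigma_2(h)$. Take polynomials $Q_n\to\varphi$ uniformly on $I$. By spectral mapping and (F1),
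$$|Q_n(0)|\le r_s(Q_n(h))\le\Big(\max_I|Q_n|\Big)^{1-\theta}\Big(\max_{\sigma_2(h)}|Q_n|\Big)^\theta\longrightarrow0.$$
This contradicts $Q_n(0)\to1$. ∎

For $x\in G$ and an integer $m\ge1$, define a second difference and a Fejér kernel by
$$\Delta_x=x+x^{-1}-2,\qquad P_{x,m}=\frac1m\Big(\sum_{j=0}^{m-1}x^j\Big)^*\Big(\sum_{j=0}^{m-1}x^j\Big).$$
The operator $P_{x,m}$ is positive semidefinite on $\ell^2$. Its coefficients are nonnegative, and its coefficient at $e$ is at least $1$. Since $P_{x,m}\Delta_x=(x^m+x^{-m}-2)/m$, we have
$$\|P_{x,m}\|_1=m,\qquad\|P_{x,m}\Delta_x\|_1\le4/m.\tag{4.1}$$
These statements hold whatever the order of $x$.

**Proposition 4.4.** *Let $1<s<q<2$. Suppose $f\in\ell^1(G)$ and $P=P_{x,m}$ satisfy*
$$\|f\|_{2\to2}\le1,\qquad r_q(f)>8C_1(s,q),\qquad4(\|f\|_1+1)\|Pf\|_1\le1.\tag{4.2}$$
*Let $\nu$ be any probability measure on $G$. Then there is a symmetric probability measure $\mu$ with $\operatorname{supp}\mu\supset\operatorname{supp}\nu$ and*
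$$\sigma_p(\mu)\not\subset\mathbb R\qquad\text{for all }p\in[1,s)\cup(s',\infty].$$
*If $f$ and $\nu$ are finitely supported, so is $\mu$.*

*Proof.* **Step 1: real coefficients.** Apply Lemma 4.1(i) to $f$ and $\bar f$. It gives $\zeta\in\mathbb T$ with $r_q(\operatorname{Re}(\bar\zeta f))>4C_1$. Replace $f$ by $\operatorname{Re}(\bar\zeta f)$. The first and third conditions in (4.2) persist, because $P$ is real and conjugation preserves the norms involved.

**Step 2: a positive approximate eigenvalue.** Put
$$\beta=|f|+\nu,\qquad A=\beta+\beta^*+2\|\beta\|_1,\qquad V=|APf|.$$
Then $A\ge\beta$ coefficientwise, and $A$ is positive semidefinite on $\ell^2$. Also $\|A\|_1=4(\|f\|_1+1)$, so $\|V\|_1\le1$.

By Lemma 4.1(ii), there is $t\in[0,1]$ such that $b=tf-V$ has $r_q(b)>C_1$. Since $\|b\|_{2\to2}\le2$, Lemma 4.2 shows that $\sigma_s(b)\cap[4,\infty)$ is nonempty. Let $\lambda$ be its largest point. It is a boundary point of $\sigma_s(b)$, so $\lambda-b$ is not bounded below on $\ell^s$.

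**Step 3: nonnegative coefficients.** Set $D=(1+AP)(\lambda-b)$. Expanding gives
$$D=\lambda+(\lambda AP-tf)+(V-tAPf)+APV.$$
Coefficientwise, $\lambda AP\ge A\ge|f|+\nu$, $V\ge tAPf$ and $APV\ge0$. Hence $D\ge\lambda+\nu$.

The operator $D$ is not bounded below on $\ell^s$, but both of its factors are invertible on $\ell^2$. For $\lambda-b$, this follows from $\lambda\ge4$. For $1+AP$, it follows because $AP$ has the same nonzero spectrum as the positive semidefinite operator $P^{1/2}AP^{1/2}$.

Therefore $\mu=D^*D/\|D\|_1^2$ is a symmetric probability measure with $0\in\sigma_s(\mu)\setminus\sigma_2(\mu)$. It has the stated support properties. Lemma 4.3 and duality complete the proof. ∎

## 5. Groups of exponential growth

To obtain the last condition in (4.2), we insert $\Delta_x$ on the left of $F$. Its negative coefficient could cause cancellation in the powers of the product. The variable $y$ prevents this by separating geodesic words from all other contributions.

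**Proposition 5.1.** *Suppose $G$ has a finitely generated subgroup of exponential growth. Then for all $1<s<q<2$, conditions (4.2) can be satisfied by a finitely supported element.*

*Proof.* **Step 1: choosing $x$.** Let $S$ be a finite symmetric generating set of the subgroup, and order $S$. Write $|g|$ for word length with respect to $S$. Call a word *normal* if it is lexicographically first among the shortest words representing its element. Subwords of normal words are normal, and distinct normal words represent distinct elements.

For $T\subset S$, let $a_T(n)$ count the normal words of length $n$ with all letters in $T$. This sequence is submultiplicative. Choose $T$ minimal subject to
$$v:=\lim_{n\to\infty} n^{-1}\log a_T(n)>0.$$
This is possible because $S$ satisfies the condition. Fix $x\in T$. Then
$$e^{vn}\le a_T(n)\le e^{vn+o(n)},\qquad a_{T\setminus\{x\}}(n)\le e^{o(n)}.\tag{5.1}$$

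Fix an integer $k$ with $k(1/q-1/2)\ge3$, and put $\alpha=1/(4k+2)$. Let $L$ be large. Let $W$ consist of all normal words over $T$ of length at most $L$, including the empty word. Then $N=|W|=e^{vL+o(L)}$.

With $F$ as in (3.1) and a further variable $z\in\mathbb T$, define
$$m=N^{2k+1},\qquad\delta=m^{-2},\qquad f=(y\Delta_x+\delta z)F.$$
Note that $\alpha\log(1/\delta)=\log N$.

**Step 2: cutting normal words into blocks.** Divide a normal word over $T$ of length $knL$ into $kn$ segments of length $L$. Mark the segments numbered $k,2k,\dots,(n-1)k$. Discard the word if at least $\alpha n$ marked segments do not contain $x$.

Summing over the possible sets of such segments, the number of discarded words is at most
$$\Big(2\,a_T(L)^{k-\alpha}\,a_{T\setminus\{x\}}(L)^\alpha\Big)^n.$$
By (5.1), the expression in parentheses is at most $\frac12e^{kvL}$ once $L$ is large. Let $E_n$ be the set of elements represented by the remaining words. Then
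$$|E_n|\ge\tfrac12e^{kvLn}\qquad(n\ge1).\tag{5.2}$$

Cut each remaining word once in every marked segment. Make the cut immediately before an occurrence of $x$ if there is one, and at the end of the segment otherwise. This produces $n$ blocks, each of one of the forms
$$x\,u_0\cdots u_k\qquad\text{or}\qquad u_0\cdots u_k,\qquad u_i\in W.\tag{5.3}$$
The second form is needed only for the first block and after a marked segment without $x$. It is therefore used at most $\alpha n+1$ times.

**Step 3: the lowest coefficient.** Expand $f^n$. A term chooses, in each of the $n$ factors, one of
$$yx,\qquad yx^{-1},\qquad-2y,\qquad\delta z,$$
followed by words $u_0,\dots,u_k$. These choices spell a word $w$ over $S$. The exponent of $y$ in the term is $|w|$ plus the number of times $-2y$ was chosen.

If $w$ represents $g$, then $|w|\ge|g|$. Hence the polynomial $f^n(g)$ is divisible by $y^{|g|}$, and terms of $y$-degree exactly $|g|$ never use $-2y$. The coefficient of $y^{|g|}$ is therefore
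$$\sum_j\delta^jz^jQ_j(Z),$$
where every $Q_j$ has nonnegative integer coefficients.

For $g\in E_n$, the decomposition (5.3) of its normal word shows that $Q_j\ne0$ for some $j\le\alpha n+1$. Apply (F3) with the variables ordered $y,z,Z$. Since $\delta\le1$, we get
$$\mathbb E\log|f^n(g)|\ge(\alpha n+1)\log\delta=-n\log N+\log\delta.$$
By (5.2) and Lemma 3.2,
$$\mathbb E\log r_q(f)\ge kvL/q-\log N.\tag{5.4}$$

**Step 4: normalization.** Put $M=5N\|Z\|^k$ and $f_0=f/M$. Lemma 3.1 gives $\|f_0\|_{2\to2}\le1$. By (3.2) and (5.4),
$$\mathbb E\log r_q(f_0)\ge\Big(\frac kq-\frac k2-2\Big)vL-o(L)\ge vL-o(L).$$
For large $L$, we can therefore fix $y,z,Z$ with $r_q(f_0)>8C_1$.

Since $\|Z\|\ge1$, we have $M\ge5N$, and so $\|f_0\|_1\le N^k$. By (4.1),
$$\|P_{x,m}f_0\|_1\le\Big(\frac4m+m\delta\Big)\frac{N^{k+1}}{5N}=N^{-k-1}.$$
Thus $4(\|f_0\|_1+1)\|P_{x,m}f_0\|_1\le8/N\le1$ for large $L$, and $f_0$ satisfies (4.2). ∎

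## 6. Groups with an ICC quotient

The next lemma is an $\ell^q$ version of Omland's resolvent iteration [Om], with a prescribed left factor. It uses the switching elements of [FHTV].

**Lemma 6.1.** *Let $\Gamma$ be ICC, $1\le q<\infty$ and $0\ne u\in\mathbb C\Gamma$. There is $w\in\ell^1(\Gamma)$ with $\|w\|_1\le1$ and $r_q(uw)\ge\|u\|_q/8$.*

*Proof.* Let $\mathcal A$ be the operator norm closure of $\mathbb C\Gamma$ on $\ell^q(\Gamma)$. For $X\in\mathcal A$, put $[X]=\|X1_{\{e\}}\|_q\le\|X\|$. We claim that
$$\sup_{\gamma\in\Gamma}[X\gamma X]\ge[X]^2.\tag{6.1}$$
Both sides are norm continuous in $X$, so we may assume $X$ has finite support $E$.

Consider distinct pairs $(a,b),(a',b')\in E\times E$. An equality $a\gamma b=a'\gamma b'$ forces $a\ne a'$ and
$$\gamma^{-1}(a'^{-1}a)\gamma=b'b^{-1}.$$
It therefore confines $\gamma$ to one coset of the centralizer of $a'^{-1}a$, which has infinite index. By B. H. Neumann's lemma [Ne], finitely many cosets of infinite-index subgroups cannot cover $\Gamma$. So for some $\gamma$ all the products $a\gamma b$ are distinct, and then $[X\gamma X]=[X]^2$. This proves (6.1).

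Normalize $\|u\|_q=8$. Suppose that $r_q(uw)<1$ on the whole closed unit ball of $\ell^1(\Gamma)$. Then
$$R(w)=(1-uw)^{-1}u\in\mathcal A$$
is continuous on that ball. We construct a sequence $w_j$, starting with $w_0=0$, such that
$$\|w_{j+1}-w_j\|_1\le2^{-j-1},\qquad[R(w_j)]\ge2^{j+3}.$$

Given $w_j$, use (6.1) to choose $\gamma$ with $[R(w_j)\gamma R(w_j)]\ge2^{2j+5}$. Since $\|w_j\|_1\le1-2^{-j}$, the function $\zeta\mapsto R(w_j+\zeta\gamma)$ is holomorphic near the disc $|\zeta|\le2^{-j-1}$. Its derivative at $0$ is $R(w_j)\gamma R(w_j)$. By Cauchy's estimate, some $\zeta$ on the boundary circle satisfies
$$[R(w_j+\zeta\gamma)]\ge2^{-j-1}\,2^{2j+5}=2^{j+4}.$$
Put $w_{j+1}=w_j+\zeta\gamma$.

The sequence $w_j$ converges in the closed unit ball, while $\|R(w_j)\|\to\infty$. This contradicts continuity. ∎

**Proposition 6.2.** *If $G$ has an ICC quotient, then for all $1<s<q<2$, conditions (4.2) can be satisfied by some $f\in\ell^1(G)$.*

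*Proof.* If $G$ is not amenable, Proposition 5.1 applies. So assume $G$ is amenable. Let $\pi:G\to\Gamma$ be an ICC quotient, and choose $x$ with $\pi(x)\ne e$.

Define Rudin–Shapiro sequences in $\Delta_x\,\mathbb CG$ by
$$a_0=b_0=\Delta_x,\qquad a_{j+1}=a_j+b_jt_j,\qquad b_{j+1}=a_j-b_jt_j.$$
Since $\Gamma$ is infinite, we can choose $t_j\in G$ so that $\pi(a_j)$ and $\pi(b_jt_j)$ have disjoint supports. Then $\|\pi a_j\|_q^q=\|\pi b_j\|_q^q\ge2^j$.

The element $a_ja_j^*+b_jb_j^*$ doubles at each step, so $\|a_j\|_{2\to2}^2\le2^{j+5}$. Since $q<2$, for large $j$ the element $u=2^{-(j+5)/2}a_j$ satisfies
$$\|u\|_{2\to2}\le1,\qquad\|\pi u\|_q>64C_1.$$

Apply Lemma 6.1 to $\pi u$. Lift the resulting $w$ to $\tilde w\in\ell^1(G)$ with the same norm, and put $f=u\tilde w$. Then $\|f\|_{2\to2}\le1$, and transference (F5) gives $r_q(f)\ge r_q(\pi f)>8C_1$. Finally, $f\in\Delta_x\ell^1(G)$, so $\|P_{x,m}f\|_1\to0$ by (4.1). Hence (4.2) holds for large $m$. ∎

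## 7. Proofs of Theorems A and B

**(b)⇒(c)** is immediate, since $\mu$ is self-adjoint on $\ell^2$.

**(c)⇒(a).** Suppose (a) fails, and let $\varepsilon>0$. Choose $1<s<q<2$ with $1/s-1/2<\varepsilon$. Apply Proposition 5.1 for Theorem A, or Proposition 6.2 for Theorem B, and then apply Proposition 4.4. The resulting $\mu$ has non-real $\ell^p$-spectrum whenever $|1/p-1/2|\ge\varepsilon$. Taking $\nu$ uniform on a prescribed finite set gives the last assertion of Theorem A.

**(a)⇒(b).** This direction follows from earlier work [Hu, Ba, Lu, Om]. We include a proof for completeness. In both theorems $G$ is amenable, and it suffices to show
$$r_1(f)\le\|f\|_{2\to2}\tag{7.1}$$
for all $f$ in the relevant algebra, $\mathbb CG$ or $\ell^1(G)$.

Indeed, let $d$ belong to that algebra and be invertible on $\ell^2$. Apply (7.1) to $1-cd^*d$ and $1-cdd^*$ for small $c>0$. It follows that $d$ is invertible in $\ell^1(G)$, and hence on every $\ell^p$. Conversely, if $d$ is invertible on $\ell^p$ with $p<\infty$, its inverse commutes with right translations. By (F5), $d$ is then invertible on $\ell^2$. The case $p=\infty$ follows by duality.

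For Theorem A, (7.1) is (3.3), applied in the subgroup generated by the support of $f$.

For Theorem B, we follow Ludwig's method [Lu], as adapted in [Om]. Take $\lambda\in\sigma_1(f)$ with $|\lambda|=r_1(f)$, and put $a=f-\lambda$. Since $\lambda$ is an approximate eigenvalue, the left ideal $\ell^1(G)a$ is proper, and so is its closure. Thus some nonzero $\varphi\in\ell^\infty(G)$ annihilates it.

Let $\mathcal C$ be the cone of bounded positive semidefinite kernels $K$ on $G\times G$ such that
$$\sum_ha(h)K(gh,g')=0\qquad(g,g'\in G).$$
It contains $\varphi(g)\overline{\varphi(g')}$, and $G$ acts on it by simultaneous left translation. Write $K\preceq K'$ if $K'-K$ is positive semidefinite.

Call $K\in\mathcal C$ *normalized* if $\sup|K|\le1$ and $K(e,e)\ge1/2$. Since $\sup|K|=\sup_gK(g,g)$, every nonzero $K$ can be normalized by translation and scaling. The normalized kernels form a compact set under pointwise convergence. By compactness and Zorn's lemma, there is a normal subgroup $H$ that is maximal among those fixing some normalized kernel. Let $K$ be a normalized kernel fixed by $H$.

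Suppose $H\ne G$. Since $G/H$ is not ICC, it contains a finite, symmetric, conjugation-invariant set $C$ generating a nontrivial normal subgroup $M$. The centre of $M$ has finite index in $M$, so $M$ has polynomial growth. For $0<t<1$, the kernel
$$K_t=\sum_{\gamma\in M}t^{|\gamma|_C}\,\gamma K$$
is therefore a nonzero $H$-invariant element of $\mathcal C$. It satisfies $cK_t\preceq t^{-1}K_t$ for all $c\in C$.

Both properties survive normalization, because $H$ is normal and $C$ is conjugation-invariant. As $t\to1$, a cluster point $K'$ of the normalized kernels satisfies $cK'\preceq K'$ for all $c\in C$. Since $C=C^{-1}$, the kernel $K'$ is fixed by the preimage of $M$ in $G$. This contradicts maximality.

Hence $K$ is $G$-invariant. We can write $K(g,g')=\langle\rho(g)\xi,\rho(g')\xi\rangle$ for a unitary representation $\rho$ with cyclic vector $\xi\ne0$. The defining condition of $\mathcal C$ gives $\rho(a)\xi=0$. Therefore $|\lambda|\le\|\rho(f)\|\le\|f\|_{2\to2}$ by (F5), which proves (7.1). ∎
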